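\documentclass[12pt]{amsart}
\usepackage{fullpage, amsthm, amsmath, amssymb, esint, enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Reg}{Reg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}

\title{Rectifiability of the Free Boundary for $C^2$ Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the classical obstacle problem when the obstacle is $C^2$, with no condition on the modulus of continuity of its Hessian. Assuming only that its Laplacian is negative, we show that the whole free boundary is rectifiable and has locally finite $(n-1)$-dimensional measure, and that blowups are unique almost everywhere. The regular part, which need not be $C^1$, is a vanishing chord arc surface. This upgrades the Reifenberg flatness proved by Blank. Rectifiability fails for $C^{1,1}$ obstacles with continuous Laplacian. The main step is a packing estimate for the balls in which the free boundary changes direction.
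\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the free boundary in the obstacle problem is rectifiable, with locally finite area, whenever the obstacle is $C^2$ and has negative Laplacian. The classical area bounds of Brezis and Kinderlehrer \cite{BK} and Caffarelli \cite{C81} come from differentiating the equation, and they use a third derivative of the obstacle. For $C^2$ obstacles the available description is due to Blank \cite{Bl}: the regular part of the free boundary is vanishing Reifenberg flat. Such a set may have infinite area and no tangent planes. To our knowledge it has been open whether a $C^2$ obstacle can produce one.

We first fix the terminology. Let $D\subset\R^n$ be open, $n\ge2$, and let $\psi\in C(D)$.

\begin{defin}
A function $u\in C(D)$ {\bf solves the obstacle problem} with obstacle $\psi$ if $u\ge\psi$, $u$ is superharmonic in $D$, and $u$ is harmonic in $\Omega:=\{u>\psi\}$. We write
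$$v:=u-\psi,\qquad \Lambda:=\{v=0\},\qquad \Gamma:=D\cap\partial\Omega,\qquad v_{x,r}(y):=r^{-2}v(x+ry).$$
The set $\Lambda$ is the {\bf contact set} and $\Gamma$ is the {\bf free boundary}. A {\bf blowup} at $x\in\Gamma$ is a locally uniform limit of $v_{x,r_j}$ with $r_j\downarrow0$. We call $x$ {\bf regular}, and write $x\in\Reg$, if some blowup at $x$ is a positive multiple of a {\bf half-space solution} $\frac12(y\cdot e)_+^2$, $|e|=1$.
\end{defin}

A set is {\bf rectifiable} if, up to an $\HH$-null set, it is covered by countably many Lipschitz graphs. The next notion is due to Semmes \cite{Se} and to Kenig and Toro \cite{KT}. We write $\omega_{n-1}$ for the volume of the unit ball of $\R^{n-1}$.

\begin{defin}\label{def:vca}
A relatively open set $\Sigma\subset\Gamma$ is {\bf vanishing Reifenberg flat} if for each compact $K\subset\Sigma$ there are unit vectors $e=e(x,r)$ and numbers $\varepsilon(r)\to0$ such that, for $x\in K$, small $r$ and $y\in B_r(x)$,
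\begin{equation}\label{eq:flat}
(y-x)\cdot e>\varepsilon(r)r\ \Rightarrow\ y\in\Omega,\qquad (y-x)\cdot e<-\varepsilon(r)r\ \Rightarrow\ y\in\Lambda.
\end{equation}
It is a {\bf vanishing chord arc surface} if in addition, uniformly in $x\in K$ as $r\downarrow0$,
\begin{equation}\label{eq:vca}
\frac{\HH(\Gamma\cap B_r(x))}{\omega_{n-1}r^{n-1}}\to1,\qquad \fint_{\Gamma\cap B_r(x)}|\nu-e(x,r)|^2\,d\HH\to0.
\end{equation}
Here $\nu$ is the measure theoretic inner normal of $\Omega$. Thus $\nu$ is locally in $\mathrm{VMO}$.
\end{defin}

For smooth obstacles with $\Delta\psi<0$ the regular set is a smooth hypersurface \cite{C77, KN}. Blank found the modulus of continuity at which $C^1$ regularity is lost.

\begin{thm*}[Blank \cite{Bl}]
Suppose that $\Delta\psi$ is continuous and negative. Then $\Reg$ is relatively open and vanishing Reifenberg flat. If $\Delta\psi$ is Dini continuous, then $\Reg$ is a $C^1$ hypersurface. Without the Dini condition it may spiral infinitely often around a point.
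\end{thm*}

Blank and Hao \cite{BH} extended the flatness statement to $\mathrm{VMO}$ data. Monneau \cite{Mo} obtained pointwise expansions under Dini conditions, and Focardi, Gelli and Spadaro \cite{FGS} stratified the singular set for H\"older right hand sides. A $C^2$ obstacle need not satisfy any Dini condition. This case appears in the recent work of McCann, O'Brien and Rankin on the monopolist's problem \cite[Section 4]{MOR}. They deduce from Blank's theorem that the regular set is a $C^\alpha$ submanifold for each $\alpha<1$, which bounds its dimension but not its measure.

Our main result covers regular and singular points together.

\begin{thm}[Main Theorem]\label{thm:main}
Let $u$ solve the obstacle problem with $\psi\in C^2(D)$, and suppose $\Delta\psi<0$ on $\Gamma$. Then $\Gamma$ is rectifiable. For each compact $K\subset D$ there is $r_K>0$ such that, if $x\in\Gamma\cap K$ and $0<s\le r\le r_K$, then $\Gamma\cap B_r(x)$ can be covered by $C_n(r/s)^{n-1}$ balls of radius $s$. In particular,
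\begin{equation}\label{eq:upper}
\HH(\Gamma\cap B_r(x))\le C_nr^{n-1},
\end{equation}
and $\Lambda$ has locally finite perimeter in $D$.
\end{thm}

The radius $r_K$ depends only on $n$, $\dist(K,\partial D)$, a lower bound for $-\Delta\psi$ on $\Gamma\cap K$, and the modulus of continuity of $D^2\psi$ near $K$. On the regular set we obtain the sharp asymptotic constant in \eqref{eq:upper}.

\begin{thm}\label{thm:vca}
Under the hypotheses of Theorem \ref{thm:main}, $\Reg$ is a vanishing chord arc surface.
\end{thm}

This parallels the theorem of Kenig and Toro \cite{KT} on Poisson kernels with logarithm in $\mathrm{VMO}$. There the bound \eqref{eq:upper} is a hypothesis, whereas here it is a conclusion.

For rectifiability alone, a pointwise assumption on the obstacle is enough.

\begin{thm}\label{thm:point}
Let $u$ solve the obstacle problem with $\psi\in C(D)$, and suppose $\Delta\psi\le-c_0<0$ in the sense of distributions. Let $\Gamma_2$ be the set of $x\in\Gamma$ at which $\psi(y)=Q_x(y)+o(|y-x|^2)$ for some quadratic polynomial $Q_x$, and put $f(x):=-\Delta Q_x$. Then $\Gamma_2$ is rectifiable. For $\HH$-a.e.\ $x\in\Gamma_2$ the limit $\lim_{r\downarrow0}v_{x,r}$ exists, and it equals $\frac12f(x)(y\cdot e)_+^2$ or $\frac12f(x)(y\cdot e)^2$ for some unit vector $e$.
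\end{thm}

The following examples show the limits of these results.

\begin{prop}\label{prop:examples}
For $n=2$ there are solutions of the obstacle problem, with $\Delta\psi$ continuous and negative, of each of the following kinds.
\begin{enumerate}[(a)]
\item $\psi\in C^2$, and every half-space solution is a blowup at the origin.
\item $\psi\in C^{1,1}$, and $\Gamma$ is a purely unrectifiable Jordan curve.
\item $\psi\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $\Gamma=\Reg$ is a purely unrectifiable Jordan curve.
\end{enumerate}
\end{prop}

By (a), Theorem \ref{thm:vca} cannot be improved to $C^1$ regularity, and blowups need not be unique everywhere. By (b) and (c), the proof has to use the continuity of the full Hessian of $\psi$, and not only that of its trace.

Here is how it does so. Suppose that $D^2\psi$ is close to a constant matrix $A$ with $\tr A=-1$, and that at some scale $v$ is close to a function of $y\cdot e$. Consider
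\begin{equation}\label{eq:Phi}
\Phi:=1+Ae\cdot e-\partial_{ee}u.
\end{equation}
This function is exactly harmonic in $\Omega$. Up to a small error, it is the Laplacian of $v$ in the directions perpendicular to $e$. The error is bounded uniformly over all smaller scales, so nothing has to be summed over scales. Since global solutions are convex, $\Phi$ is almost nonnegative. It is small at the initial scale, and it has a definite size wherever $v$ stops resembling a function of $y\cdot e$. The places where this happens therefore have small harmonic measure in a Lipschitz subdomain of $\Omega$. By Dahlberg's theorem \cite{Da} they also have small area.

Several ingredients are classical. Applying Harnack's inequality to second derivatives goes back to Caffarelli \cite{C77}. Stopping when an approximating plane has turned is a device from the corona constructions of David and Semmes \cite{DS}. The final induction on covers is of the type used by Naber and Valtorta \cite{NV}, and blowups with moving centers are used as in \cite{KT}.

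Section \ref{sec:prelim} collects the results we quote and proves a compactness lemma. Section \ref{sec:pack} contains the packing estimate. We iterate it in Section \ref{sec:measure} to prove Theorems \ref{thm:main} and \ref{thm:point}, and we prove Theorem \ref{thm:vca} in Section \ref{sec:vca}. The classification of blowups near regular points is deferred to Appendix \ref{app:class}, and the examples to Appendix \ref{app:ex}.

\section{Notation and Preliminary Results}\label{sec:prelim}

\subsection{Global solutions}
Let $\G$ be the set of $V\in C^{1,1}_{\rm loc}(\R^n)$ such that
\begin{equation}\label{eq:model}
V\ge0,\qquad \Delta V=\chi_{\{V>0\}},
\end{equation}
and $0\in\partial\{V>0\}$. We use the following facts from Caffarelli's theory; see \cite{C77, C98, PSU}.

\begin{thm}\label{thm:caff}\
\begin{enumerate}[(i)]
\item Solutions of \eqref{eq:model} in $B_2$ satisfy $\|V\|_{C^{1,1}(B_1)}\le C_n(1+\sup_{B_2}V)$. Locally uniform limits of solutions are solutions, and $\G$ is compact under locally uniform convergence.
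\item Every $V\in\G$ is convex.
\item Let $V\in\G$. If $\{V=0\}$ has empty interior, then $V$ is a homogeneous quadratic polynomial. Otherwise $\partial\{V>0\}$ is a $C^1$ hypersurface, with normal $\nu$ pointing into $\{V>0\}$, and $V_{y,\rho}(z)\to\frac12(z\cdot\nu(y))_+^2$ as $\rho\downarrow0$, locally uniformly in $y\in\partial\{V>0\}$ and $z\in\R^n$.
\end{enumerate}
\end{thm}

For a unit vector $e$, let $\M_e$ be the set of elements of $\G$ which depend only on $y\cdot e$. These are the functions
\begin{equation}\label{eq:oneD}
\tfrac12(\pm y\cdot e)_+^2+\tfrac12(\mp y\cdot e-a)_+^2,\qquad a\in[0,\infty].
\end{equation}
Their zero sets are hyperplanes, slabs or half-spaces. A convex function on $\R^n$ which vanishes on a hyperplane is constant on every parallel hyperplane. Hence
\begin{equation}\label{eq:hyper}
V\in\G\ \text{and}\ V=0\text{ on a hyperplane normal to }e\quad\Longrightarrow\quad V\in\M_e.
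\end{equation}
For $W\in C(\overline B_1)$ we define
$$d_e(W):=\min_{M\in\M_e}\max_{\overline B_1}|W-M|,\qquad h(W):=\min_{|e|=1}\max_{y\in\overline B_1}\big|W(y)-\tfrac12(y\cdot e)_+^2\big|.$$

\subsection{Admissible sets and compactness}
Fix $\kappa\in(0,1]$. Unless we say otherwise, constants may depend on $n$ and $\kappa$. The letter $A$ denotes a symmetric matrix with $\tr A=-1$. No constant depends on $A$.

\begin{defin}
Let $0<\eta\le1/2$. A set $F\subset\Gamma$ is {\bf $(\eta,A)$-admissible at scale $r$} if, for every $x\in F$, we have $B_{r/\eta}(x)\subset D$, $\Delta\psi\le-\kappa$ in this ball, and there is a quadratic polynomial $P_x$ with $D^2P_x=A$ and
$$|\psi(y)-P_x(y)|\le\eta|y-x|^2\qquad\text{for }y\in B_{r/\eta}(x).$$
\end{defin}

Admissibility is preserved when we shrink $F$, decrease $r$ or increase $\eta$.

\begin{lem}\label{lem:compact}
For each $j$ let $u_j$ solve an obstacle problem, and let $\{x_j\}$ be $(\eta_j,A_j)$-admissible at scale $r_j$, where $\eta_j\to0$. Along a subsequence, $V_j:=(v_j)_{x_j,r_j}$ converges locally uniformly to some $V\in\G$. Moreover:
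\begin{enumerate}[(i)]
\item if $y_j\in\partial\{V_j>0\}$ and $y_j\to y$, then $y\in\partial\{V>0\}$;
\item on any compact subset of the interior of $\{V=0\}$, we have $V_j=0$ for large $j$;
\item $D^2u_j(x_j+r_j\,\cdot\,)-A_j\to D^2V$ locally uniformly in $\{V>0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale so that $x_j=0$ and $r_j=1$, and omit the index $j$ for the moment. Put $z=u-P_0$ and $\phi=\psi-P_0$. Then $|\phi|\le\eta|y|^2$, $z\ge\phi$ and $z(0)=0$. Also $\Delta z\le1$, with equality in $\{z>\phi\}$.

Let $R<1/\eta$. Since $z-|y|^2/2n$ is superharmonic, $\fint_{B_R}z\le R^2$. Since $z\ge-\eta R^2$ in $B_R$, this gives $\fint_{B_R}z_+\le2R^2$. The function $(z-\eta R^2)_+$ is subharmonic in $B_R$, because $\Delta z=1$ where it is positive. Hence $|z|\le C_nR^2$ in $B_{R/2}$.

Now let $R<1/(2\eta)$, and let $w$ solve \eqref{eq:model} in $B_R$ with boundary values $z+\eta R^2\ge0$. On the open set $\{w>z+\eta R^2\}$ we have $w>0$, so $w-z$ is subharmonic there. On $\{w<z-\eta R^2\}$ we have $z>\phi$, so $z-w$ is subharmonic there. By the maximum principle both sets are empty, that is, $|w-z|\le\eta R^2$ in $B_R$. Theorem \ref{thm:caff}(i) and a diagonal argument now give a subsequence along which $z_j$ converges locally uniformly to a solution $V$ of \eqref{eq:model} in $\R^n$. The functions $V_j=z_j-\phi_j$ have the same limit.

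In $\{V_j>0\}$ we have $\Delta V_j\ge\kappa$. If $V_j(y)>0$, the maximum principle for $V_j-\kappa|\cdot-y|^2/2n$ in $\{V_j>0\}\cap B_t(y)$ gives
\begin{equation}\label{eq:nondeg}
\sup_{B_t(y)}V_j\ge\kappa t^2/2n
\end{equation}
whenever $\overline B_t(y)\subset B_{1/\eta_j}$. By continuity this also holds for $y\in\partial\{V_j>0\}$. Statements (i) and (ii) follow, and (i) shows that $V\in\G$. Finally, near any compact subset of $\{V>0\}$, the functions $z_j-V$ are eventually harmonic and tend to zero. This proves (iii).
\end{proof}

The next lemma is essentially contained in \cite{Bl, BH}. We prove the form we need in Appendix \ref{app:class}.

\begin{lem}\label{lem:class}
There is $\eta_1>0$ with the following property. In the setting of Lemma \ref{lem:compact}, suppose also that $\{x_j\}$ is $(\eta_1,A_j)$-admissible at a scale $t_j$, with $h((v_j)_{x_j,t_j})\le1/5$ and $r_j/t_j\to0$. Then $V$ is a half-space solution.
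\end{lem}

\subsection{Positive harmonic functions in Lipschitz domains}
Write $y=(y',y_n)$. Let $g$ be $1$-Lipschitz on $\R^{n-1}$, with $|g|\le1/7$ on $\{|y'|\le1/10\}$, and put
\begin{equation}\label{eq:U}
U:=\{y:\ |y'|<1/10,\ g(y')<y_n<1/2\},\qquad Z:=e_n/3.
\end{equation}
The Lipschitz character of $U$ is controlled by $n$. For $Q\in\partial U$ let
$$Nw(Q):=\sup\{w(Y):\ Y\in U,\ |Y-Q|\le100\dist(Y,\partial U)\}.$$

\begin{thm}[Hunt--Wheeden, Dahlberg]\label{thm:dahl}
There are $C,\theta>0$, depending only on $n$, such that every harmonic $w\ge0$ in $U$ satisfies
$$\HH(\{Q\in\partial U:\ Nw(Q)\ge\tau\})\le C\,(w(Z)/\tau)^\theta\qquad\text{for all }\tau>0.$$
\end{thm}

This combines two standard facts about the harmonic measure $\omega^Z$ of $U$. The first is the weak type bound $\omega^Z(\{Nw\ge\tau\})\le Cw(Z)/\tau$ (see \cite{HW} and \cite[Section 5]{JK}). The second is the $A_\infty$ bound $\HH(E)\le C\omega^Z(E)^\theta$ for Borel sets $E\subset\partial U$ \cite{Da}.

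\section{The Packing Estimate}\label{sec:pack}

This section is devoted to the following proposition.

\begin{prop}\label{prop:pack}
Given $0<\lambda\le10^{-3}$ and $\gamma>0$, there are $\delta,\eta>0$ such that the following holds. Let $F$ be $(\eta,A)$-admissible at scale $\rho$ and contained in a ball of radius $\rho/100$. Suppose that $d_e(v_{x,\rho})\le\delta$ for all $x\in F$. Define
$$r(x):=\sup\{t\in(0,\rho]:\ d_e(v_{x,t})\ge\lambda\},\qquad\sup\emptyset:=0.$$
\begin{enumerate}[(i)]
\item There are two $1$-Lipschitz graphs $G_\pm$ over $e^\perp$ with $\dist(x,G_+\cup G_-)\le r(x)$ for all $x\in F$.
\item There are countably many $x_i\in F$, with $r(x_i)>0$, such that
$$\{x\in F:\ r(x)>0\}\subset\bigcup_iB_{10r(x_i)}(x_i),\qquad\sum_ir(x_i)^{n-1}\le\gamma\rho^{n-1}.$$
\end{enumerate}
\end{prop}

We need two lemmas. Let $S:=\{y\in\overline B_1:\ y\cdot e\ge1/4\}$. The first lemma says that one side of $x$ stays inside $\Omega$ as long as $v$ is close to $\M_e$.

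\begin{lem}\label{lem:side}
Let $0<t_0\le1$, and suppose $d_e(v_{x,t})\le10^{-3}$ for all $t\in[t_0,1]$. Then for one choice of sign, independent of $t$, we have $v_{x,t}\ge1/200$ on $\pm S$ for all $t\in[t_0,1]$.
\end{lem}

\begin{proof}
Each $M\in\M_e$ equals $1/2$ at $e$ or at $-e$. Replacing $e$ by $-e$ if necessary, we may assume that
\begin{equation}\label{eq:ind}
v_{x,s}(e)\ge2/5
\end{equation}
holds for $s=t_0$.

Suppose \eqref{eq:ind} holds for some $s\ge t_0$, and let $s\le t\le\min\{2s,1\}$. Choose $M\in\M_e$ within $10^{-3}$ of $v_{x,t}$ on $\overline B_1$. By \eqref{eq:oneD} there is $b\in[0,\infty]$ such that $M(y)=\frac12(y\cdot e-b)_+^2$ when $y\cdot e\ge0$. With $q=s/t\in[1/2,1]$ we get
$$\tfrac12(q-b)_+^2\ge\tfrac25q^2-10^{-3}\ge0.396\,q^2,$$
so $b\le q/8$. On $S$ this gives $v_{x,t}\ge\frac12(\frac18)^2-10^{-3}\ge1/200$. If $t=2s$, then $b\le1/16$ and $v_{x,t}(e)\ge\frac12(\frac{15}{16})^2-10^{-3}\ge2/5$. So \eqref{eq:ind} holds at $2s$, and the lemma follows by induction.
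\end{proof}

The second lemma describes the harmonic function $\Phi$ of \eqref{eq:Phi} on that side. It is important that $c$ does not depend on $\varepsilon$.

\begin{lem}\label{lem:Phi}
For each $\lambda>0$ there is $c>0$ with the following property. For each $\varepsilon>0$ there are $\delta,\eta>0$ such that, if $\{x\}$ is $(\eta,A)$-admissible at scale $t$ and $v_{x,t}\ge1/200$ on $S$, then:
\begin{enumerate}[(a)]
\item $\Phi\ge-\varepsilon$ on $x+tS$;
\item if $d_e(v_{x,t})\le\delta$, then $\Phi\le\varepsilon$ on $x+tS$;
\item if $d_e(v_{x,t})\ge\lambda$, then $\Phi(x+te)\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
Rotate so that $e=e_n$. Let $\G_S$ be the compact set of $V\in\G$ with $V\ge1/200$ on $S$. For such $V$, the function
$$\Phi_V:=1-\partial_{nn}V=\sum_{i<n}\partial_{ii}V$$
is harmonic in $\{V>0\}$, and it is nonnegative because $V$ is convex. If $d_e(V)=0$, then $\Phi_V=0$ on $S$.

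Conversely, suppose $\Phi_V(e)=0$. Then $\Phi_V$ vanishes on the component $O$ of $\{V>0\}$ which contains $e$. Since $D^2V\ge0$, we get $D^2V=e\otimes e$ in $O$. The set $\partial O$ is nonempty, and $V$ and $\nabla V$ vanish on it. Hence $V=\frac12(y_n-a)^2$ in $O$ for some $a$, and $\partial O\subset\{y_n=a\}$. It follows that $O$ is a half-space and that $V$ vanishes on $\{y_n=a\}$. By \eqref{eq:hyper}, $V\in\M_e$.

The map $V\mapsto\Phi_V(e)$ is continuous on $\G_S$, because the difference of two elements is harmonic in a fixed neighborhood of $e$. We have just shown that it is positive on the compact set $\{V\in\G_S:\ d_e(V)\ge\lambda\}$. Choose $c>0$ so that it is at least $2c$ there.

If the lemma failed for some $\varepsilon$, one of (a), (b), (c) would fail along a sequence with $\delta_j,\eta_j\to0$. Lemma \ref{lem:compact} gives a limit $V\in\G_S$, and the rescaled functions $\Phi_j$ converge to $\Phi_V$ uniformly on $S$. Each of the three failures contradicts the corresponding property of $\Phi_V$ proved above.
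\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pack}]
We may assume that $\rho=1$, $e=e_n$ and $F\subset B_{1/100}$. Take $c$ from Lemma \ref{lem:Phi}. Let $\varepsilon>0$, to be fixed at the end, and take the corresponding $\delta$ and $\eta$, with $\delta\le10^{-4}\lambda$.

The family $\M_e$ is invariant under rescaling, so $d_e(v_{x,t})\le\delta/t^2$ for $x\in F$ and $t\le1$. Hence $r(x)\le1/100$. By continuity in $t$, we have $d_e(v_{x,t})\le\lambda$ for all positive $t\in[r(x),1]$, with equality at $t=r(x)$ if $r(x)>0$.

Let $F_\pm$ be the set of $x\in F$ such that $v_{x,t}\ge1/200$ on $\pm S$ for all positive $t\in[r(x),1]$. Lemma \ref{lem:side} gives $F=F_+\cup F_-$. (If $r(x)=0$, use a sign which occurs for a sequence $t_0\downarrow0$.) By symmetry it is enough to treat $F_+$, with $\gamma/2$ in place of $\gamma$. We may assume $F_+\ne\emptyset$.

\medskip
\noindent{\bf Step 1: a sawtooth domain.} Define the $1$-Lipschitz function
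$$g(y'):=\inf_{x\in F_+}\big(x_n+r(x)+|y'-x'|\big),$$
and let $G_+$ be its graph. We claim that
\begin{equation}\label{eq:above}
y\in B_{3/4}\ \text{and}\ y_n>g(y')\quad\Longrightarrow\quad y\in\Omega\ \text{and}\ \Phi(y)\ge-\varepsilon.
\end{equation}
Indeed, $y_n-x_n>r(x)+|y'-x'|$ for some $x\in F_+$. Then $t:=|y-x|$ lies in $(r(x),1]$ and $y\in x+tS$. So \eqref{eq:above} follows from the definition of $F_+$ and Lemma \ref{lem:Phi}(a).

No point of $F_+$ lies in $\Omega$, so \eqref{eq:above} and the definition of $g$ give
\begin{equation}\label{eq:near}
x_n\le g(x')\le x_n+r(x)\qquad\text{for }x\in F_+.
\end{equation}
This proves (i).

We have $|g|\le13/100$ on $\{|y'|\le1/10\}$, so we may define $U$ and $Z$ by \eqref{eq:U}. By \eqref{eq:above}, $w:=\Phi+\varepsilon$ is a nonnegative harmonic function in $U$. For any $x\in F_+$ we have $Z\in x+S$. Lemma \ref{lem:Phi}(b) therefore gives
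\begin{equation}\label{eq:top}
w(Z)\le2\varepsilon.
\end{equation}

\medskip
\noindent{\bf Step 2: $w$ is large near each stopping point.} Let $x\in F_+$ with $r:=r(x)>0$, and put $X=x+re$. The ball $B_{r/2}(X)$ is covered by the sets $x+tS$ with $r\le t\le3r/2$. So $w$ is harmonic and nonnegative in this ball. By Lemma \ref{lem:Phi}(c), $w(X)\ge c$. Harnack's inequality gives $w(Y)\ge c_nc$ at the point $Y:=X+re/8$.

The ball $B_{r/16}(Y)$ lies in the cone $\{y_n>x_n+r+|y'-x'|\}$, and hence in $U$. Every $Q\in G_+\cap B_{2r}(x)$ lies on $\partial U$ and satisfies $|Y-Q|\le4r\le100\dist(Y,\partial U)$. Therefore
\begin{equation}\label{eq:big}
Nw\ge c_nc\qquad\text{on }G_+\cap B_{2r}(x).
\end{equation}
By \eqref{eq:near}, this set contains the intersection of $G_+$ with a ball of radius $r$ centered on $G_+$. Its area is thus at least $c_nr^{n-1}$.

\medskip
\noindent{\bf Step 3: summation.} By Vitali's lemma there are points $x_i\in F_+$, with $r(x_i)>0$, such that the balls $B_{2r(x_i)}(x_i)$ are disjoint and the balls $B_{10r(x_i)}(x_i)$ cover $\{x\in F_+:r(x)>0\}$. By \eqref{eq:big}, Theorem \ref{thm:dahl} and \eqref{eq:top},
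$$\sum_ir(x_i)^{n-1}\le C_n\HH(\{Nw\ge c_nc\})\le C_n(\varepsilon/c)^\theta.$$
We choose $\varepsilon$ so that the right hand side is at most $\gamma/2$.
\end{proof}

\section{$\Gamma$ is Rectifiable and has Finite Measure}\label{sec:measure}

We first show that, after a bounded change of scale, an admissible set is either small or a union of pieces to which Proposition \ref{prop:pack} applies.

\begin{lem}\label{lem:split}
Given $\delta,\gamma>0$ there are $\eta,\rho_0>0$ with the following property. If $F$ is $(\eta,A)$-admissible at scale $1$ and $\diam F\le1$, then for some $\rho\in[\rho_0,1/2]$ one of the following holds.
\begin{enumerate}[(I)]
\item $F$ is covered by at most $\gamma\rho^{1-n}$ balls of radius $\rho$.
\item $F$ is a union of at most $C_n\rho^{1-n}$ sets $F^k$. Each $F^k$ lies in a ball of radius $\rho/100$, and there is a unit vector $e^k$ with $d_{e^k}(v_{x,\rho})\le\delta$ for all $x\in F^k$.
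\end{enumerate}
The constant $C_n$ depends only on $n$.
\end{lem}

\begin{proof}
Suppose that sets $F_j$ violate the statement, with $\eta_j\to0$ and $\rho_{0,j}\to0$. Translate so that $0\in F_j$, and let $V$ be the limit given by Lemma \ref{lem:compact}. Put $E:=\partial\{V>0\}\cap\overline B_1$. By Lemma \ref{lem:compact}(i), $\sup_{x\in F_j}\dist(x,E)\to0$. It suffices to find one $\rho$ for which (I) or (II) holds for all large $j$.

If $\{V=0\}$ is a subspace of dimension at most $n-2$, then $E$ is covered by $C_n\rho^{2-n}$ balls of radius $\rho/2$. Taking $\rho$ small gives (I).

Otherwise, by Theorem \ref{thm:caff}(iii), either $V=\frac12(y\cdot e)^2$ or $\{V=0\}$ has interior. In the first case put $\nu\equiv e$. In both cases we can choose $\rho\le1/2$ so that
$$d_{\nu(z)}(V_{y,\rho})\le\delta/2\qquad\text{whenever }y,z\in E\text{ and }|y-z|\le\rho.$$
The set $E$ lies in the boundary of the compact convex set $\{V=0\}\cap\overline B_2$. This boundary is the image of $\partial B_3$ under the nearest point projection, which is $1$-Lipschitz. So $E$ is covered by $C_n\rho^{1-n}$ balls $B_{\rho/200}(z_k)$ with $z_k\in E$.

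Assign $x\in F_j$ to $F_j^k$ if a point of $E$ nearest to $x$ lies in $B_{\rho/200}(z_k)$, and let $e^k=\nu(z_k)$. Since $\rho$ is fixed and $v_j\to V$ locally uniformly, (II) holds for large $j$.
\end{proof}

Call $x\in\Gamma$ {\bf $\lambda$-stable} if $\limsup_{t\downarrow0}d_e(v_{x,t})\le\lambda$ for some unit vector $e$. Let $\mathcal N(F,s)$ be the least number of balls of radius $s$ needed to cover $F$.

\begin{prop}\label{prop:step}
For each $0<\lambda\le10^{-3}$ there are $\eta\in(0,\lambda]$ and $C_1$ such that the following holds. If $F$ is $(\eta,A)$-admissible at scale $r$ and $\diam F\le r$, then $F=F_*\cup\bigcup_iF_i$ for a countable family $\{F_i\}$, where:
\begin{enumerate}[(i)]
\item $F_*$ lies in finitely many Lipschitz graphs and consists of $\lambda$-stable points;
\item $\diam F_i\le r_i$ for numbers $r_i>0$ with $\sum_ir_i^{n-1}\le(r/2)^{n-1}$;
\item $\mathcal N\big(F_*\cup\bigcup_{r_i\le s}F_i,\ s\big)\le C_1(r/s)^{n-1}$ for $0<s\le r$.
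\end{enumerate}
\end{prop}

\begin{proof}
Assume $r=1$. Let $\gamma=\gamma(n)$ be small. Take $\delta$ from Proposition \ref{prop:pack}, then $\rho_0$ from Lemma \ref{lem:split}, and let $\eta\le\lambda$ be small enough for both results. Let $\rho$ be given by Lemma \ref{lem:split}. For $s\ge\rho$, statement (iii) follows from $\mathcal N(F,s)\le C_ns^{-n}\le C_n\rho_0^{-1}s^{1-n}$. So we need only check it for $s<\rho$.

In case (I), let $F_*=\emptyset$, let the $F_i$ be the intersections of $F$ with the covering balls, and put $r_i=2\rho$. Then (ii) holds for small $\gamma$, and the set in (iii) is empty when $s<\rho$.

In case (II), apply Proposition \ref{prop:pack} to each $F^k$. Let $F_*$ consist of the points whose stopping radius vanishes in one of these applications. This gives (i). Let the $F_i$ be the sets $F^k\cap B_{10r(x_i)}(x_i)$ from all the applications, and put $r_i=20r(x_i)$. Then
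$$\sum_ir_i^{n-1}\le C_n\rho^{1-n}\cdot20^{n-1}\gamma\rho^{n-1}\le2^{1-n}$$
for small $\gamma$. The part of the set in (iii) coming from $F^k$ lies in a ball of radius $\rho$, within distance $s$ of two $1$-Lipschitz graphs. It is covered by $C_n(\rho/s)^{n-1}$ balls of radius $s$. Summing over $k$ gives (iii).
\end{proof}

\begin{cor}\label{cor:iterate}
Under the hypotheses of Proposition \ref{prop:step}, $F$ is rectifiable, $\HH$-a.e.\ point of $F$ is $\lambda$-stable, and
\begin{equation}\label{eq:cover}
\mathcal N(F,s)\le2C_1(r/s)^{n-1}\qquad\text{for }0<s\le r.
\end{equation}
\end{cor}

\begin{proof}
Each $F_i$ satisfies the hypotheses of Proposition \ref{prop:step} at the scale $r_i\le r/2$, so we may iterate. After $m$ steps, the points not yet placed in a set of type $F_*$ are covered by sets with $\sum\diam^{n-1}\le2^{-m}r^{n-1}$. The points which are never placed thus form an $\HH$-null set. This proves the first two assertions.

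For \eqref{eq:cover}, fix $s$ and induct on the least integer $m\ge1$ with $r<2^ms$. The inductive hypothesis applies to each $F_i$ with $r_i>s$, and there are no such $F_i$ when $m=1$. Hence
$$\mathcal N(F,s)\le C_1(r/s)^{n-1}+\sum_{r_i>s}2C_1(r_i/s)^{n-1}\le2C_1(r/s)^{n-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
The mean value inequality for $\psi+c_0|y|^2/2n$ shows that $f\ge c_0$ on $\Gamma_2$. It is enough to treat $\Gamma_{2,m}:=\{x\in\Gamma_2:f(x)\le m\}$ for each integer $m\ge c_0$. Put $\kappa=c_0/2m$, fix $\lambda\le10^{-3}$, and take $\eta$ from Proposition \ref{prop:step}.

Let $B$ be a rational symmetric matrix with $\beta:=-\tr B\in[c_0/2,2m]$, and let $r>0$ be rational. Let $F(B,r)$ be the set of $x\in\Gamma_{2,m}$ such that $\{x\}$ is $(\eta,B/\beta)$-admissible at scale $r$ for the pair $(u/\beta,\psi/\beta)$. These countably many sets cover $\Gamma_{2,m}$: given $x$, take $B$ close to $D^2Q_x$ and then $r$ small. On $F(B,r)$ we have $|f/\beta-1|\le2n\eta\le2n\lambda$.

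Divide each $F(B,r)$ into countably many sets of diameter at most $r$, and apply Corollary \ref{cor:iterate}. This shows that $\Gamma_{2,m}$ is rectifiable. It also shows that for a.e.\ $x\in\Gamma_{2,m}$ and every $\lambda=10^{-k}$, $k\ge3$, there are $e_\lambda$ and $\beta_\lambda$ with
\begin{equation}\label{eq:stable}
\limsup_{t\downarrow0}d_{e_\lambda}(v_{x,t}/\beta_\lambda)\le\lambda,\qquad|f(x)/\beta_\lambda-1|\le2n\lambda.
\end{equation}

Fix such an $x$, and let $e$ be a limit point of $e_\lambda$ as $\lambda\downarrow0$. By Lemma \ref{lem:compact}, each sequence $v_{x,t_j}/f(x)$ with $t_j\downarrow0$ has a subsequence converging to an element of $\G$. Let $\mathcal B$ be the set of these limits. It is closed and invariant under rescaling. By \eqref{eq:stable}, $d_e=0$ on $\mathcal B$. Hence $\mathcal B\subset\M_e$.

If $\mathcal B=\{\frac12(y\cdot e)^2\}$ we are done. Otherwise $\mathcal B$ contains a function \eqref{eq:oneD} with $a>0$. Rescaling it, we see that $\mathcal B$ contains a half-space solution. So $h(v_{x,t}/f(x))\le1/5$ for some arbitrarily small $t$. Lemma \ref{lem:class} then gives $\mathcal B\subset\{\frac12(\pm y\cdot e)_+^2\}$. The continuous function $t\mapsto v_{x,t}(e)/f(x)$ thus has no limit points at $0$ other than $0$ and $1/2$. It must converge, and $\mathcal B$ has only one element.
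\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Rectifiability follows from Theorem \ref{thm:point}, applied near each point of $\Gamma$.

Take $\kappa=1/2$ and $\lambda=10^{-3}$, so that $\eta$ and $C_1$ in Proposition \ref{prop:step} depend only on $n$. Let $x\in\Gamma\cap K$. Divide $u$ and $\psi$ by $-\Delta\psi(x)$, and put $A=D^2\psi(x)$. If $r_K$ is small and $r\le r_K$, then $B_{3r/\eta}(x)\subset D$ and $\|D^2\psi-A\|\le\eta/n$ in this ball. By Taylor's formula, $\Gamma\cap B_r(x)$ is $(\eta,A)$-admissible at scale $2r$. The covering bound now follows from \eqref{eq:cover}, and it implies \eqref{eq:upper}. A set whose topological boundary has locally finite $\HH$ measure has locally finite perimeter.
\end{proof}

\section{The Regular Set is a Vanishing Chord Arc Surface}\label{sec:vca}

In this section $\psi$ is as in Theorem \ref{thm:main} and $f:=-\Delta\psi$.

\begin{lem}\label{lem:pseudo}
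The set $\Reg$ is relatively open in $\Gamma$. If $x_j\in\Gamma$, $x_j\to x_0\in\Reg$ and $r_j\downarrow0$, then a subsequence of $v_{x_j,r_j}/f(x_j)$ converges to a half-space solution, and the conclusions of Lemma \ref{lem:compact} hold along it.
\end{lem}

\begin{proof}
Take $\kappa=1/2$. Given $\eta$, the set $\{x\}$ is $(\eta,D^2\psi(x)/f(x))$-admissible for the pair $(u/f(x),\psi/f(x))$ at all small scales, uniformly for $x\in\Gamma$ near $x_0$. Choose a scale $t$ at which this holds with $\eta=\eta_1$, and at which $h(v_{x_0,t}/f(x_0))<1/5$. The same inequality holds at all $x\in\Gamma$ near $x_0$. Lemmas \ref{lem:compact} and \ref{lem:class} show that these points are regular, and they also give the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vca}]
Lemma \ref{lem:pseudo} and Lemma \ref{lem:compact}(ii) give \eqref{eq:flat} on compact subsets of $\Reg$.

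\medskip
\noindent{\bf Step 1: the upper bound for the area.} Let $K\subset\Reg$ be compact, $x_j\in K$ and $r_j\downarrow0$. After passing to a subsequence, $v_{x_j,r_j}/f(x_j)\to\frac12(y\cdot e)_+^2$. Fix $\lambda\le10^{-3}$ and $\gamma>0$. For each $j$ divide $u$ and $\psi$ by $f(x_j)$. For large $j$, Proposition \ref{prop:pack} applies to $F=\Gamma\cap B_{r_j}(x_j)$ with $\rho=100r_j$ and this $e$. By part (ii) of that proposition and \eqref{eq:upper},
\begin{equation}\label{eq:bad}
\HH(\{x\in F:\ r(x)>0\})\le C_n\gamma r_j^{n-1}.
\end{equation}

Now let $x\ne y$ be points of $F$ with $r(x)=r(y)=0$, and put $t=|x-y|$. By Lemma \ref{lem:pseudo}, once $j$ is large (independently of $x$ and $y$) there is a unit vector $\xi$ with
$$\max_{z\in\overline B_1}\big|v_{x,t}(z)-\tfrac12(z\cdot\xi)_+^2\big|\le\lambda,\qquad|(y-x)\cdot\xi|\le\lambda t.$$
We also have $d_e(v_{x,t})\le\lambda$, and every element of $\M_e$ vanishes on $e^\perp$. Hence $\frac12(z\cdot\xi)_+^2\le2\lambda$ on $e^\perp\cap\overline B_1$. So the component of $\xi$ perpendicular to $e$ has length at most $2\sqrt\lambda$, and $|(y-x)\cdot e|\le3\sqrt\lambda\,|y-x|$.

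It follows that $\{x\in F:r(x)=0\}$ lies on a $4\sqrt\lambda$-Lipschitz graph over a disc of radius $r_j$. Together with \eqref{eq:bad} this gives
$$\limsup_j\frac{\HH(\Gamma\cap B_{r_j}(x_j))}{\omega_{n-1}r_j^{n-1}}\le1+8\lambda+C_n\gamma.$$
Since $\lambda$, $\gamma$ and the sequence were arbitrary, we have, uniformly in $x\in K$,
\begin{equation}\label{eq:sharp}
\HH(\Gamma\cap B_r(x))\le(1+o(1))\,\omega_{n-1}r^{n-1}.
\end{equation}

\medskip
\noindent{\bf Step 2: the lower bound and the normal.} The set $\Omega$ has locally finite perimeter, and by \eqref{eq:flat} it has density $1/2$ at each regular point. By Federer's theorem \cite[Theorem 16.2]{Ma}, $\HH$-a.e.\ regular point belongs to the reduced boundary. The Gauss--Green formula in $\Omega\cap B_r(x)$ and \eqref{eq:flat} give
$$\int_{\Gamma\cap B_r(x)}\nu\,d\HH=\int_{\Omega\cap\partial B_r(x)}\frac{y-x}{r}\,d\HH(y)=\omega_{n-1}r^{n-1}\big(e(x,r)+o(1)\big).$$
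The first equality holds for a.e.\ $r$. The equality of the outer terms extends to all small $r$ by approximating $r$ from below. It gives the lower bound which matches \eqref{eq:sharp}. It also gives
$$\fint_{\Gamma\cap B_r(x)}|\nu-e(x,r)|^2\,d\HH=2-2\,e(x,r)\cdot\fint_{\Gamma\cap B_r(x)}\nu\,d\HH\to0.$$
This is \eqref{eq:vca}.
\end{proof}

\appendix

\section{Blowups near Regular Points: Proof of Lemma \ref{lem:class}}\label{app:class}

If $W\in\G$ and $h(W)\le1/5$, then $W(e)\ge3/10$ and $W(-e)\le1/5$ for some $e$. So $W$ is not even, and by Theorem \ref{thm:caff}(iii) its zero set has interior.

\medskip
\noindent{\bf Claim.} {\it There are $\eta_1,\theta_1>0$ such that, if $\{x\}$ is $(\eta_1,A)$-admissible at scale $t$ and $h(v_{x,t})\le1/5$, then $h(v_{x,\theta t})\le1/5$ for some $\theta\in[\theta_1,1/2]$.}

\medskip
If not, take counterexamples with both constants tending to zero. Lemma \ref{lem:compact} gives a limit $W\in\G$ with $h(W)\le1/5$. By Theorem \ref{thm:caff}(iii), $h(W_{0,\theta})<1/5$ for some $\theta\in(0,1/2]$. This $\theta$ works for all late terms of the sequence, which is a contradiction.

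Now let $V$ be as in Lemma \ref{lem:class}. By iterating the Claim, we see that each interval $[\theta_1s,s]$ with $s\le t_j$ contains a scale $t$ with $h((v_j)_{x_j,t})\le1/5$. Since $t_j/r_j\to\infty$, there are $R_k\to\infty$ with $h(V_{0,R_k})\le1/5$. Along a subsequence, $V_{0,R_k}\to W\in\G$. Then $h(W)\le1/5$, so $\{W=0\}$ is a closed convex set with interior and with $C^1$ boundary.

Consider the closed convex cone $T:=\{y:\ V(sy)=0\text{ for all }s>0\}$. Clearly $T\subset\{W=0\}$. If $y$ is an interior point of $\{W=0\}$, then \eqref{eq:nondeg} gives $V(R_ky)=0$ for large $k$. Since $\{V=0\}$ is convex and contains $0$, we get $y\in T$. Thus $T=\{W=0\}$.

A cone whose boundary is a $C^1$ hypersurface through the vertex is a half-space. So $V$ vanishes on $\{y\cdot e\le0\}$ for some $e$. By \eqref{eq:hyper} and \eqref{eq:oneD}, $V=\frac12(y\cdot e)_+^2$. \qed

\section{Examples: Proof of Proposition \ref{prop:examples}}\label{app:ex}

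We identify $\R^2$ with $\mathbb C$.

\subsection{A spiral}
Spiraling free boundaries were first constructed by Blank \cite{Bl}. The following example is explicit enough to check that the obstacle is $C^2$.

For small $\rho>0$ let $L=\log(1/\rho)$ and $\alpha=\log L$. On the spirally slit disc
$$\{z=\rho e^{i\theta}:\ 0<\rho<\rho_0,\ |\theta-\alpha(\rho)|<\pi\}$$
the function $a(z):=\log(L-i\theta)$ is holomorphic. We have $a-\alpha=\log(1-i\theta/L)\to0$ as $\rho\to0$. The derivatives of $a$ and $\alpha$ of order $k=1,2$ are $O(\rho^{-k}L^{-1})$.

Put $\phi=\theta-\alpha$. Take $\chi\in C_c^\infty(-\pi,\pi)$ with $\chi=1$ on $[-\pi/2,\pi/2]$, and define
$$\psi:=-\frac{\rho^2}4+\frac{\chi(\phi)}4\operatorname{Re}\big[z^2(e^{-2ia}-e^{-2i\alpha})\big],\qquad v:=\frac{\rho^2}2(\cos\phi)_+^2.$$
The second term of $\psi$ extends smoothly by zero across the slit. Its derivatives of order $k\le2$ are $o(\rho^{2-k})$. Hence $\psi\in C^2(B_{\rho_0})$, and $\Delta\psi<0$ if $\rho_0$ is small. Also $v\in C^{1,1}$.

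In $\{v>0\}$ the function $u:=\psi+v$ equals $\frac14\operatorname{Re}(z^2e^{-2ia})$, which is harmonic. Almost everywhere else $\Delta u=\Delta\psi<0$. So $u$ solves the obstacle problem. Finally, $v_{0,r}(y)-\frac12(y\cdot e^{i\alpha(r)})_+^2\to0$ locally uniformly, and $\alpha(r)\to\infty$ continuously as $r\downarrow0$. This proves (a).

\subsection{Unrectifiable free boundaries}
Define $\varphi$ on the unit disc by
$$\log\varphi'(z)=c\sum_{k\ge1}k^{-1/2}z^{2^k},$$
with $c>0$ small. The series is lacunary and its coefficients tend to zero. So $(1-|z|^2)|\varphi''/\varphi'|$ is uniformly small, and
\begin{equation}\label{eq:bloch}
\big|1-|z|^2\big|\,|\varphi''/\varphi'|\to0\qquad\text{as }|z|\to1.
\end{equation}
By Becker's univalence criterion and \cite[Section 11.2]{Po}, $\varphi$ maps the disc conformally onto a domain $\Omega_+$ bounded by an asymptotically conformal quasicircle $J$. In particular $J$ is vanishing Reifenberg flat and has zero area. The conformal map of $\{|z|>1\}$ onto the exterior of $J$ also satisfies \eqref{eq:bloch}.

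The coefficients are not square summable, so $\log\varphi'$ has a finite radial limit almost nowhere \cite[Chapter V]{Zy}. By McMillan's twist and sector theorems \cite[Chapter 6]{Po}, the points where $J$ has a tangent form an $\mathcal H^1$-null set. Suppose that $J$ met a Lipschitz graph in a set $E$ of positive length. At each density point of $E$ where the graph is differentiable, vanishing flatness would force $J$ to have a tangent. So $J$ is purely unrectifiable.

On each side of $J$, use the conformal map $\varphi$ of that side to define
$$d(\varphi(z)):=\tfrac12\big|1-|z|^2\big|\,|\varphi'(z)|,$$
and set $d=0$ on $J$. Near $J$, Koebe's estimates give $d\simeq\dist(\cdot,J)$ and $|\nabla d|+d|D^2d|\le C$. Direct computation gives
$$d\,\Delta d=|\nabla d|^2-1,\qquad|\nabla d|\circ\varphi=\Big|\bar z-\tfrac12(1-|z|^2)\frac{\varphi''}{\varphi'}\Big|.$$
Thus $w:=d^2/2$ is $C^{1,1}$ near $J$, and $\Delta w=2|\nabla d|^2-1$ off $J$. By \eqref{eq:bloch}, $\Delta w$ extends to a continuous function $f$ with $f=1$ on $J$. Let $D$ be a bounded neighborhood of $J$ in which $1/2\le f\le2$.

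For (b), take $\psi=-w$ and $u=0$ in $D$.

For (c), let $\psi$ be the Newtonian potential satisfying $\Delta\psi=-f\chi_D$, and put $u=\psi+w\chi_{\Omega_+}$. Then $\Delta u=-f\chi_{D\setminus\Omega_+}$ in $D$, so $u$ solves the obstacle problem and $\Gamma=J$. At each point of $J$, every blowup lies in $\G$ and vanishes on a half-plane bounded by a line through the origin. Hence every point of $J$ is regular. \qed

\begin{thebibliography}{MOR26}

\bibitem[Bl01]{Bl} I. Blank, Sharp results for the regularity and stability of the free boundary in the obstacle problem. {\it Indiana Univ. Math. J.} {\bf 50} (2001), 1077--1112.

\bibitem[BH15]{BH} I. Blank and Z. Hao, Reifenberg flatness of free boundaries in obstacle problems with VMO ingredients. {\it Calc. Var. PDE} {\bf 53} (2015), 943--959.

\bibitem[BK74]{BK} H. Brezis and D. Kinderlehrer, The smoothness of solutions to nonlinear variational inequalities. {\it Indiana Univ. Math. J.} {\bf 23} (1974), 831--844.

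\bibitem[C77]{C77} L. Caffarelli, The regularity of free boundaries in higher dimensions. {\it Acta Math.} {\bf 139} (1977), 155--184.

\bibitem[C81]{C81} L. Caffarelli, A remark on the Hausdorff measure of a free boundary, and the convergence of coincidence sets. {\it Boll. Un. Mat. Ital. A} (5) {\bf 18} (1981), 109--113.

\bibitem[C98]{C98} L. Caffarelli, The obstacle problem revisited. {\it J. Fourier Anal. Appl.} {\bf 4} (1998), 383--402.

\bibitem[Da77]{Da} B. Dahlberg, Estimates of harmonic measure. {\it Arch. Rational Mech. Anal.} {\bf 65} (1977), 275--288.

\bibitem[DS93]{DS} G. David and S. Semmes, ``Analysis of and on Uniformly Rectifiable Sets.'' Amer. Math. Soc., Providence, 1993.

\bibitem[FGS15]{FGS} M. Focardi, M. S. Gelli and E. Spadaro, Monotonicity formulas for obstacle problems with Lipschitz coefficients. {\it Calc. Var. PDE} {\bf 54} (2015), 1547--1573.

\bibitem[HW70]{HW} R. Hunt and R. Wheeden, Positive harmonic functions on Lipschitz domains. {\it Trans. Amer. Math. Soc.} {\bf 147} (1970), 507--527.

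\bibitem[JK82]{JK} D. Jerison and C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains. {\it Adv. Math.} {\bf 46} (1982), 80--147.

\bibitem[KT03]{KT} C. Kenig and T. Toro, Poisson kernel characterization of Reifenberg flat chord arc domains. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 36} (2003), 323--401.

\bibitem[KN77]{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems. {\it Ann. Scuola Norm. Sup. Pisa} (4) {\bf 4} (1977), 373--391.

\bibitem[Ma12]{Ma} F. Maggi, ``Sets of Finite Perimeter and Geometric Variational Problems.'' Cambridge Univ. Press, Cambridge, 2012.

\bibitem[MOR26]{MOR} R. J. McCann, L. D. O'Brien and C. Rankin, On the Hausdorff dimension and singularities of the monopolist's free boundary curve. {\it Preprint} (2026), arXiv:2603.14100.

\bibitem[Mo09]{Mo} R. Monneau, Pointwise estimates for Laplace equation. Applications to the free boundary of the obstacle problem with Dini coefficients. {\it J. Fourier Anal. Appl.} {\bf 15} (2009), 279--335.

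\bibitem[NV17]{NV} A. Naber and D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. {\it Ann. of Math.} {\bf 185} (2017), 131--227.

\bibitem[PSU12]{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, ``Regularity of Free Boundaries in Obstacle-Type Problems.'' Amer. Math. Soc., Providence, 2012.

\bibitem[Po92]{Po} Ch. Pommerenke, ``Boundary Behaviour of Conformal Maps.'' Springer, Berlin, 1992.

\bibitem[Se91]{Se} S. Semmes, Chord-arc surfaces with small constant, I. {\it Adv. Math.} {\bf 85} (1991), 198--223.

\bibitem[Zy59]{Zy} A. Zygmund, ``Trigonometric Series,'' Vol. I. Cambridge Univ. Press, Cambridge, 1959.

\end{thebibliography}
\end{document}
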